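\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\fS}{{\mathfrak S}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\spt}{spt}

\begin{document}

\title[Failure of generic regularity for special Lagrangians]{Smoothing of a toric Calabi-Yau cone and the failure of generic regularity for special Lagrangians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Singularities of special Lagrangians cannot always be avoided by making the ambient structure generic. We construct a simply connected compact Calabi-Yau threefold and a homology class which contains special Lagrangian cycles, every one of which has two conical singular points. This remains true after any small change of the complex structure, the K\"ahler class and the K\"ahler metric. The proof rescales a degenerating family at the apex of a toric Calabi-Yau cone, where a moment map determines all compact special Lagrangian cycles.
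\end{abstract}

\maketitle

\section{Introduction}

Let $(M,J,\omega)$ be a K\"ahler manifold of complex dimension three and $\Omega$ a nowhere vanishing holomorphic $3$-form. The triple $(J,\omega,\Omega)$ is called an almost Calabi-Yau structure. It is a Calabi-Yau structure if
\begin{equation}\label{CY}
\frac{\omega^3}{3!}=\frac{\sqrt{-1}}{8}\,\Omega\wedge\overline\Omega,
\end{equation}
and then the metric is Ricci-flat. In either case the forms $\re(e^{-\sqrt{-1}\vartheta}\Omega)$ have comass one for a unique metric conformal to the K\"ahler metric, and we use that metric to measure mass. A \emph{special Lagrangian cycle} is a compactly supported integral $3$-current without boundary which is calibrated by one of these forms. If a homology class contains such a cycle, then its special Lagrangian cycles are exactly its mass minimizers.

The basic singular example in $\C^3$ is the Harvey-Lawson cone \cite{HL}
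$$
C=\{|z_1|=|z_2|=|z_3|,\ z_1z_2z_3\in[0,\infty)\}.
$$
It is the limit as $a\to0$ of three families of smooth special Lagrangians
$$
A_j^a=\{|z_j|^2-a=|z_k|^2=|z_l|^2,\ z_1z_2z_3\in[0,\infty)\},\qquad a>0,
$$
where $\{j,k,l\}=\{1,2,3\}$.

Singularities are the main obstacle to counting special Lagrangians \cite{J0} and to constructing them by flows or continuity methods. Joyce proposed to control them by taking the almost Calabi-Yau structure generic \cite{J5,J6}; see Li \cite{Li} for a recent account. In the usual picture the cone $C$ then appears in codimension one, at the end of a family of smooth special Lagrangians. The generic regularity problem asks whether singular cycles can be dispensed with in codimension zero:
\begin{quote}
\emph{For a generic structure on a compact Calabi-Yau threefold, does every homology class which contains a special Lagrangian cycle contain a smooth one?}
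\end{quote}
We show that the answer is no. This holds whether ``generic'' refers to Ricci-flat metrics or to all K\"ahler metrics, and whether ``smooth'' means embedded or immersed.

\begin{theorem}\label{main}
There exist a simply connected projective threefold $M$ with a Calabi-Yau structure of holonomy $SU(3)$, a $C^\infty$-neighborhood $\mathcal U$ of this structure in the space of all almost Calabi-Yau structures on the smooth manifold $M$, and a class $\delta\in H_3(M,\Z)$, such that the following hold for every structure in $\mathcal U$.
\begin{enumerate}
\item The class $\delta$ contains a special Lagrangian cycle.
\item Every special Lagrangian cycle in $\delta$ has multiplicity one and is homeomorphic to the suspension of $T^2$. It is smooth except at two points, where its tangent cones are isomorphic to $C$.
\end{enumerate}
In particular every mass minimizer in $\delta$ is singular, and no closed immersed special Lagrangian submanifold represents $\delta$.
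\end{theorem}

The earlier results closest to Theorem \ref{main} start from a given singular cycle. Joyce proved that singular points modelled on $C$ persist under deformations satisfying cohomological conditions \cite{J2}. He also found topological conditions under which one or two such points can be smoothed \cite[\S10]{J5}, and his conjectures in \cite{J7} make room for singular objects. Imagi \cite{Im1} showed that the condition is necessary for a cycle with one singular point. In \cite{Im2} he constructed such a cycle for a K\"ahler metric which is not required to be Ricci-flat. These results describe a neighborhood of one cycle, whereas the problem above concerns a whole homology class. To our knowledge no class as in Theorem \ref{main} was known, even in the almost Calabi-Yau setting. For general Riemannian metrics, persistent singularities of mass minimizers were constructed by Liu \cite{Liu}.

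Our approach comes from Futaki, Hattori and Yamamoto \cite{FHY}. They let a Riemannian cone take the place of Euclidean space, rescale at its apex, and in the toric Calabi-Yau case cut out special Lagrangians by a moment map and one holomorphic function. We rescale a family of compact threefolds at the point where it acquires a toric cone singularity. The threefolds have no continuous symmetry, but the limit $V$ has an action of $T^2$. Its moment map shows that $V$ contains only one special Lagrangian cycle $L$, up to multiplicity and orientation, and $L$ is a suspension of $T^2$. Smoothing one vertex of $L$ forces the Liouville class in $H^1(T^2,\R)$ onto a union $Y$ of three rays, while smoothing the other forces it onto $-Y$. Since $Y\cap(-Y)=\{0\}$, neither vertex can be smoothed. This comparison needs the K\"ahler form to be exact near $L$, so we build $M$ in such a way that all of $H^2(M,\R)$ vanishes there.

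Several other ingredients are due to others. The manifold $V$ is one of Altmann's smoothings \cite{Alt}, and torus invariant special Lagrangians in such manifolds were studied by Goldstein \cite{Go} and Gross \cite{Gr}. Hein and Sun \cite{HS} used their theorem on conical metrics, on which we rely, to find smooth special Lagrangian vanishing cycles of nodes. Our gluing of metrics is of the type found in \cite{BR,Ch,Be}.

The sections are arranged in the following way. In section 2 we describe the cone and its smoothing $V$, and in section 3 we classify the special Lagrangian cycles in $V$ (Theorem \ref{unique}). In section 4 we construct the compact threefolds. In section 5 we show that their rescaled Ricci-flat metrics converge to that of $V$ (Theorem \ref{metric}). Section 6 treats the deformations of $L$, and section 7 the special Lagrangians close to $C$. In section 8 we combine these results to prove Theorem \ref{main}.

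\section{A toric Calabi-Yau cone and its smoothing}

We normalize $d^c$ by $dd^c=\frac{\sqrt{-1}}2\partial\bar\partial$. Let $E=\C^2\otimes\C^2\otimes\C^2$, with coordinates $x_{ijk}$, $i,j,k\in\{0,1\}$. Let $W\subset E$ be the set of decomposable tensors, that is, the affine cone over $P=\PP^1\times\PP^1\times\PP^1$. Put
$$
\ell=x_{000}+x_{111},\qquad V_t=W\cap\{\ell=t\},\qquad V=V_1 .
$$
The divisor $D=\{\ell=0\}\subset P$ is a smooth, anticanonically embedded del Pezzo surface of degree six. Thus $\ell$ is a submersion on $W\setminus\{0\}$, the fiber $V_0$ is the cone over $D$, and $V\cong P\setminus D$. The dilation $m_s(x)=s^3x$ maps $V$ onto $V_{s^3}$.

Write $x=x_{000}\,(1,z_1)\otimes(1,z_2)\otimes(1,z_3)$. The form $x_{000}\,dx_{000}\wedge dz_1\wedge dz_2\wedge dz_3$ extends to a nowhere vanishing form on $W\setminus\{0\}$. Dividing it by $d\ell$ we get holomorphic volume forms $\Omega_{V_t}$ with $m_s^*\Omega_{V_{s^3t}}=s^3\Omega_{V_t}$. On $V$ we have
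\begin{equation}\label{Omega}
\Omega_V=\frac{dz_1\wedge dz_2\wedge dz_3}{(1+z_1z_2z_3)^2}=dw\wedge\frac{dz_1}{z_1}\wedge\frac{dz_2}{z_2},
\qquad w=x_{111}=\frac{z_1z_2z_3}{1+z_1z_2z_3}.
\end{equation}

The torus $T=\{\tau\in U(1)^3\mid\tau_1\tau_2\tau_3=1\}$ and its complexification $T^\C$ act on $W$ by $x_{ijk}\mapsto\tau_1^i\tau_2^j\tau_3^kx_{ijk}$, preserving $\ell$, $w$ and $\Omega_{V_t}$. The group $T^\C$ is the identity component of $\mathrm{Aut}(D)$. Let $\iota$ be the involution which exchanges the indices $0$ and $1$ in all three factors. It satisfies
\begin{equation}\label{iota}
\iota^*z_j=z_j^{-1},\qquad \iota^*w=1-w,\qquad\iota^*\Omega_V=-\Omega_V,\qquad\iota\tau\iota=\tau^{-1}.
\end{equation}
The manifold $V$ is covered by the chart $\{z\in\C^3\mid z_1z_2z_3\neq-1\}$ and its image under $\iota$. We denote the origin of this chart by $p_0$ and put $p_1=\iota(p_0)$. Let $K$ be the compact group generated by $T$, $\iota$, the cyclic permutation of the factors, and complex conjugation.

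The surface $D$ has a K\"ahler-Einstein metric \cite{Siu,TY}, unique up to $T^\C$ \cite{BM}. These metrics form an affine space $T^\C/T$ on which the finite group $K/T$ acts affinely, so one of them is $K$-invariant. The Calabi ansatz turns it into a Ricci-flat cone metric $dd^cr^2$ on $V_0$, with $r\circ m_s=sr$. We scale $r$ so that \eqref{CY} holds with $\Omega_{V_0}$. We then extend $r$ to a smooth positive $K$-invariant function on $W\setminus\{0\}$ with the same homogeneity. Estimates written with $O(\cdot)$ always include the corresponding scale invariant estimates for all derivatives.

\begin{proposition}\label{AC}
There is a smooth $K$-invariant function $\varphi=r^2+v$ on $V$, with $v=O(r^{-1})$, such that $\omega_V=dd^c\varphi$ and $\Omega_V$ form a Calabi-Yau structure.
\end{proposition}

\begin{proof}
On $\{1\le r\le2\}$ the manifolds $m_sV$ converge smoothly to $V_0$ at the rate $s^3$. Hence $r^2$ is strictly plurisubharmonic on $V\cap\{r\ge R\}$ for some $R$. There $dd^cr^2$ is asymptotically conical and satisfies \eqref{CY} up to a factor $1+O(r^{-3})$.

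Choose a smooth convex nondecreasing function $\kappa$ such that $\kappa(r^2)$ is constant for $r\le R$ and equals $r^2$ for $r\ge2R$. Choose a compactly supported cutoff $\chi(r)$ equal to $1$ for $r\le3R$. For small $\varepsilon>0$ the function $\phi=\kappa(r^2)+\varepsilon\chi(r)|x|^2$ is a $K$-invariant K\"ahler potential on $V$.

We use the following result \cite[Theorem 2.1]{CH}. On an asymptotically conical K\"ahler $n$-fold, if $f=O(r^\beta)$ with $-2n<\beta<-2$, then $(\omega+dd^cu)^n=e^f\omega^n$ has a unique solution $u=O(r^{\beta+2})$. Apply this to $\omega=dd^c\phi$ with $\beta=-3$ and put $\varphi=\phi+u$. The invariance of $u$ follows from its uniqueness.
\end{proof}

\section{Special Lagrangian cycles in the smoothing}

In this section we determine the special Lagrangian cycles in $V$. Let $\ft=\{\xi\in\R^3\mid\xi^1+\xi^2+\xi^3=0\}$ be the Lie algebra of $T$, and let $\epsilon_j\in\ft^*$ be the $j$-th coordinate. Since $\epsilon_1+\epsilon_2+\epsilon_3=0$, the set
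$$
Y=\R_{\ge0}\,\epsilon_1\cup\R_{\ge0}\,\epsilon_2\cup\R_{\ge0}\,\epsilon_3\subset\ft^*
$$
satisfies
\begin{equation}\label{YY}
Y\cap(-Y)=\{0\}.
\end{equation}

We regard elements of $\ft$ as vector fields and define the moment map $\mu:V\to\ft^*$ by $\mu_\xi=d^c\varphi(\xi)$, so that $d\mu_\xi=-\omega_V(\xi,\cdot)$. The action of $T$ is free except on the three coordinate axes through $p_0$, where $w=0$, and on their images under $\iota$, where $w=1$. On the $j$-th axis through $p_0$ the function $\varphi$ is radial and subharmonic, so $\mu$ is a nonnegative multiple of $\epsilon_j$ there. Together with \eqref{iota} this gives
\begin{equation}\label{axes}
\mu(\text{axes through }p_0)\subset Y,\qquad\mu(\text{axes through }p_1)\subset-Y .
\end{equation}
Put
$$
L'=\{|z_1|=|z_2|=|z_3|,\ z_1z_2z_3\in(0,\infty)\},\qquad L=L'\cup\{p_0,p_1\}.
$$
Then $L'\cong T\times(0,1)$, with $w$ as the second coordinate, and $L$ is the suspension of $T$.

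\begin{lemma}\label{L}
The set $L$ lies in $\mu^{-1}(0)$ and, suitably oriented, is a cycle calibrated by $\re\Omega_V$. There is a $T$-equivariant Darboux chart $\zeta=z+O(|z|^2)$ at $p_0$ in which $L$ coincides with $C$.
\end{lemma}

\begin{proof}
At a point with $z_1=z_2=z_3$ the value of $\mu$ is fixed by the cyclic permutation, so it is zero. Every orbit in $L'$ contains such a point. Thus $\mu|_L=0$, and $\omega_V(\xi,\cdot)$ vanishes on $L'$ for all $\xi\in\ft$. As the orbits have codimension one in $L'$, it follows that $L'$ is Lagrangian. By \eqref{Omega} the form $\Omega_V$ is real on $L'$.

The invariance of $\varphi$ and \eqref{CY} give $\varphi=\varphi(p_0)+|z|^2+O(|z|^3)$. Moser's method, with the primitive $d^c(\varphi-|z|^2)$, produces a Darboux chart which commutes with $T$, the cyclic permutation and conjugation. This chart preserves the ray $z_1=z_2=z_3\ge0$, hence also its $T$-orbit $C$.
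\end{proof}

At $p_1$ we shall always use the Darboux chart $\zeta\circ\iota$.

\begin{theorem}\label{unique}
Every compactly supported integral cycle in $V$ calibrated by $\re\Omega_V$ is a multiple of $L$.
\end{theorem}

\begin{proof}
Let $S$ be such a cycle. It is a stationary varifold, and almost all of its tangent planes are special Lagrangian. For $\xi\in\ft$ the Hessian of $\mu_\xi$ is $J$-invariant, because $\xi$ is a holomorphic Killing field. It is trace free, because $\nabla\mu_\xi=-J\xi$ preserves $\Omega_V$ and hence the volume form. Its trace over any Lagrangian plane is therefore zero. The first variation formula for the vector field $\mu_\xi\nabla\mu_\xi$ now gives
$$
\int|\nabla^S\mu_\xi|^2\,d\|S\|=0 .
$$
Since the tangent planes are Lagrangian, $\xi$ is tangent to $S$ almost everywhere. By \eqref{Omega} we have $\Omega_V(\xi_1,\xi_2,\cdot)=-dw$ for a suitable basis $\xi_1,\xi_2$ of $\ft$. Hence the tangential derivative of
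$$
\Phi=(\mu,\im w):V\to\ft^*\times\R
$$
vanishes almost everywhere on $S$.

It follows that $S$ weighted by $\chi\circ\Phi$ is stationary for every smooth $\chi\ge0$. If $\chi=1$ near a point of $\Phi(\spt S)$, the monotonicity formula bounds the mass of this varifold from below by a positive constant independent of $\chi$. So $\Phi(\spt S)$ is finite. Treating the fibers separately, we may assume that $S\ne0$ and $\spt S\subset\Phi^{-1}(c,b)$.

Near a point where $T$ acts freely, $\Phi$ is a submersion and $\re w$ has no critical point on the fibers of $\Phi$. If such a point lies in $\spt S$, then by the constancy theorem $\spt S$ contains a neighborhood of it in the fiber. Such points are dense in $\spt S$, since the axes have real dimension two. Therefore $\re w$ is not constant on $\spt S$, and its minimum and maximum are attained only on the axes. The minimum must be $0$ and the maximum $1$. Thus $b=0$, and $c\in Y\cap(-Y)=\{0\}$ by \eqref{axes}. Moreover $\spt S$ is the closure of its part in $\{0<w<1\}$.

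For $w_0\neq0,1$ the fiber $w^{-1}(w_0)$ is a free $T^\C$-orbit. On it $\varphi$ descends to a strictly convex function on $T^\C/T$, whose differential is a constant multiple of $\mu$. So this fiber meets $\mu^{-1}(0)$ in at most one $T$-orbit. By Lemma \ref{L} we obtain $\spt S\subset L$, and the constancy theorem on $L'$ shows that $S$ is a multiple of $L$.
\end{proof}

\section{A degenerating family of Calabi-Yau threefolds}

In this section we place the smoothing $\ell:W\to\C$ inside a compact family.

\begin{proposition}\label{family}
There is a flat projective family $\pi:\cM\to\Delta$ of connected threefolds $M_t$ over a disc, with trivial relative canonical bundle, and a point $o\in M_0$, with the following properties.
\begin{enumerate}
\item The map $\pi$ is a submersion outside $o$. On a neighborhood $\cN$ of $o$ it is isomorphic to $\ell:W\to\C$ on a neighborhood of $0$.
\item For $t\neq0$ the manifold $M_t$ is simply connected.
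\item For $t\ne0$ the restriction $H^2(M_t,\R)\to H^2(M_t\cap\cN,\R)$ is zero.
\end{enumerate}
\end{proposition}

The family will be a resolved quotient of a family of fiber products; related threefolds appear in \cite{In}. The symmetric group $\fS_3$ permutes the factors of $E$. Let $\ell,\ell_1,\ell_2,\ell_3$ be a basis of the invariant linear forms. On $W$ these span the coefficients of the product of three binary linear forms, so they have no common zero on $W\setminus\{0\}$. The map $f=[\ell:\ell_1:\ell_2:\ell_3]:P\to\PP^3$ is the quotient by $\fS_3$. Put
$$
Z_t=\{[y:x]\in\PP(\C\oplus E)\mid x\in W,\ \ell(x)=ty\}.
$$
Then $Z_t\cong P$ for $t\neq0$, and $Z_0$ is the projective cone over $D$. The map $f_t=[y:\ell_1:\ell_2:\ell_3]:Z_t\to\PP^3$ is a finite $\fS_3$-invariant morphism. Fix a general $\gamma\in GL(4,\C)$ and define
$$
X_t=\{(p,q)\in Z_t\times P\mid f_t(p)=\gamma f(q)\}.
$$
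The group $\fS_3$ acts diagonally on $X_t$.

\begin{lemma}\label{lef}
For $t\neq0$ the variety $X_t$ is connected and simply connected, and $H^2(X_t,\R)^{\fS_3}$ is spanned by the pull-back of the hyperplane class of $Z_t$.
\end{lemma}

\begin{proof}
We follow the method of \cite[\S9]{FL}. The variety
$$
Q=\{[x:x']\in\PP(E\oplus E)\mid x,x'\in W\setminus\{0\}\}
$$
is smooth of dimension seven. It is a $\C^*$-bundle over $P\times P$ with Chern class $\pm(h-h')$, where $h$ and $h'$ are the hyperplane classes of the two factors. This class is primitive. Hence $Q$ is simply connected, and $H^2(Q,\R)=H^2(P\times P,\R)/\R(h-h')$.

The four equations
$$
(t^{-1}\ell,\ell_1,\ell_2,\ell_3)(x)=\gamma\,(\ell,\ell_1,\ell_2,\ell_3)(x')
$$
define a linear subspace $\Lambda$ of codimension four which does not meet $\overline Q\setminus Q$. The intersection $Q\cap\Lambda$ projects isomorphically onto $X_t$. The Lefschetz theorem for smooth quasi-projective varieties \cite[Part II, \S1.2]{GM} says that the pair $(Q,Q\cap\Lambda_\varepsilon)$ is $(\dim Q-\operatorname{codim}\Lambda)$-connected, where $\Lambda_\varepsilon$ is a small neighborhood of $\Lambda$. Here this number is three, and $Q\cap\Lambda_\varepsilon$ deformation retracts onto $Q\cap\Lambda$. So $X_t$ is connected and has the same $\pi_1$ and $H^2$ as $Q$. Finally $H^2(P\times P,\R)^{\fS_3}$ is spanned by $h$ and $h'$, which agree on $X_t$.
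\end{proof}

\begin{proof}[Proof of Proposition \ref{family}]
By Kleiman's transversality theorem \cite{Kl}, $X_0$ is smooth of dimension three over the complement of the vertex of $Z_0$. Also $\gamma f$ is \'etale over the image of the vertex. So there are six points of $X_0$ over the vertex, and $\fS_3$ permutes them freely. Near each of them the family $\{X_t\}$ is isomorphic to $\{Z_t\}$, which in the chart $y=1$ is $\ell:W\to\C$. For small $t$ the family is smooth everywhere else.

The variety $X_t$ is the preimage of the diagonal of $\PP^3\times\PP^3$, so its normal bundle in $Z_t\times P$ has determinant $\mathcal O(4)$. The canonical bundles of $Z_t$ and $P$ are both $\mathcal O(-2)$. By adjunction the relative canonical bundle of $\{X_t\}$ is trivial.

The fixed loci of a $3$-cycle in $Z_0$ and in $P$ are curves. Their images in $\PP^3$ under $f_0$ and $\gamma f$ are disjoint, so the $3$-cycles act freely on $X_t$ for small $t$. The fixed loci of a transposition in $Z_0$ and in $P$ are surfaces. Hence its fixed locus in $X_0$ is nonempty and of pure dimension one. It lies in the smooth part of the family. For small $t$, therefore, the three transpositions fix three disjoint smooth families of curves. Along these curves their differentials on $X_t$ have eigenvalues $1,-1,-1$, so $\fS_3$ preserves the holomorphic volume forms.

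Blow up these families of curves to get $\widetilde X_t$, and put $M_t=\widetilde X_t/\fS_3$. This is the crepant resolution of the curves of $A_1$ singularities of $X_t/\fS_3$. We obtain a projective family with trivial relative canonical bundle which satisfies (1).

For $t\ne0$ the manifold $\widetilde X_t$ is simply connected, and $\fS_3$ is generated by elements with fixed points. This gives (2) by \cite{Ar}. By Lemma \ref{lef}, the space $H^2(M_t,\R)=H^2(\widetilde X_t,\R)^{\fS_3}$ is spanned by the classes of $\{y=0\}$ and of exceptional divisors. If $\cN$ is small, none of these divisors meets it. This gives (3).
\end{proof}

\section{Ricci-flat metrics and the rescaling at the apex}

From now on $t=s^3$ with $s>0$ small. We identify $\cN$ with a neighborhood of $0$ in $W$, so that $m_s$ embeds any given compact subset of $V$ into $M_t\cap\cN$ once $s$ is small. Shrinking $\cN$, we extend $r$ to a smooth positive function on $\cM\setminus\{o\}$.

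\begin{theorem}\label{metric}
For a suitable choice of this identification there are Calabi-Yau structures $(\omega_s,\Omega_s)$ on $M_{s^3}$ with the following behavior as $s\to0$.
\begin{enumerate}
\item[(a)] $s^{-2}m_s^*\omega_s\to\omega_V$ and $s^{-3}m_s^*\Omega_s\to\Omega_V$ smoothly on compact subsets of $V$.
\item[(b)] If $q_s\in M_{s^3}$ and $r(q_s)/s\to\infty$, then $(M_{s^3},s^{-2}\omega_s,q_s)$ converges smoothly to flat $\C^3$.
\end{enumerate}
\end{theorem}

We begin with the singular fiber. Let $\Omega_\cM$ trivialize the relative canonical bundle.

\begin{lemma}\label{sing}
After changing the identification by an element of $T^\C$, there are a closed real $(1,1)$-form $\theta$ on $\cM$ vanishing near $o$, a smooth function $\psi$ on $M_0\setminus\{o\}$ and a number $\lambda\in(0,1)$ with the following properties. The form $\omega_0=\theta+dd^c\psi$ is K\"ahler on $M_0\setminus\{o\}$ and satisfies \eqref{CY} with a constant multiple of $\Omega_\cM$. Near $o$ we have $\psi=r^2+u_0$ with $u_0=O(r^{2+\lambda})$.
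\end{lemma}

\begin{proof}
Let $\theta$ be the curvature of a Hermitian metric, flat near $o$, on a relatively ample line bundle. The variety $M_0$ has a singular Calabi-Yau metric $\omega_0=\theta+dd^c\psi$ with $\psi$ bounded; see \cite[\S1.1]{HS}. It is smoothable, and its only singularity is the cone over a K\"ahler-Einstein Fano manifold with very ample anticanonical bundle. Under these hypotheses \cite[Theorem 1.4]{HS} gives an automorphism $F$ of the germ $(V_0,0)$ and $\lambda>0$ with $|F^*\omega_0-dd^cr^2|=O(r^\lambda)$. We are free to decrease $\lambda$.

The linear part $F_1$ of $F$ is an automorphism of the cone. Since $|x|$ is comparable to $r^3$, replacing $F$ by $F_1$ only adds an error $O(r^3)$. The function $r^2\circ F_1^{-1}$ comes from a K\"ahler-Einstein metric on $D$. By \cite{BM} it is a constant multiple of $r^2\circ a$ for some $a\in T^\C$. As $a$ acts on $W$ preserving $\ell$, we may change the identification and scale $\omega_0$ so that $|dd^cu_0|=O(r^\lambda)$, where $u_0=\psi-r^2$.

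The function $u_0$ is bounded, and its Laplacian on the cone is $O(r^\lambda)$. For small $\lambda$, separation of variables \cite[\S2.1]{HS} writes $u_0$ as a finite sum of homogeneous harmonic functions of degrees in $[0,2]$, plus a term $O(r^{2+\lambda})$. The homogeneous terms are pluriharmonic, because $|dd^cu_0|\to0$. Since $H^1(V_0\setminus\{0\},\R)=0$, they are real parts of holomorphic functions. Nonconstant homogeneous holomorphic functions on $V_0$ have degree at least three. So only a constant remains, and we subtract it from $\psi$.
\end{proof}

Near $o$ the form $\Omega_\cM$ is $\Omega_{V_t}$ times a holomorphic function on $W$. We normalize $\Omega_\cM$ so that this function is $1+O(r^3)$. Then $(\omega_0,\Omega_\cM)$ satisfies \eqref{CY} on $M_0\setminus\{o\}$. Using a dilation invariant tubular neighborhood of $V_0\setminus\{0\}$ in $W\setminus\{0\}$, extend $\psi$ smoothly to $\cM\setminus\{o\}$ so that $u_0=\psi-r^2=O(r^{2+\lambda})$ still holds.

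Let $R=s|\log s|$, and let $\chi$ be a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. On $V_{s^3}$ we have $r\ge c_0s$ for a constant $c_0>0$, and the function $v_s=s^2v\circ m_s^{-1}$ is $O(s^3r^{-1})$. On $M_{s^3}$ we define
$$
\widetilde\omega_s=\theta+dd^c\bigl(\psi+\chi(r/R)(v_s-u_0)\bigr).
$$
On $\{r\le R\}$ this is the rescaled form $\omega_V$. On $\{R\le r\le2R\}$ it differs from $dd^cr^2$ by $O(R^\lambda+s^3R^{-3})$. On $\{r\ge2R\}$ it is the restriction of $\theta+dd^c\psi$ to a fiber whose scale invariant distance from $M_0$ is $O(s^3r^{-3})$. Hence $\widetilde\omega_s$ is K\"ahler for small $s$. Let $f_s$ be the logarithm of the ratio of the two sides of \eqref{CY} for $(\widetilde\omega_s,\Omega_\cM)$. In the three regions we have, respectively,
\begin{equation}\label{error}
f_s=O(r^3),\qquad f_s=O(R^\lambda+s^3R^{-3}),\qquad f_s=O(s^3r^{-3}).
\end{equation}

Take any points $q_s\in M_{s^3}$. Along a subsequence $(M_{s^3},r(q_s)^{-2}\widetilde\omega_s,q_s)$ converges smoothly, up to scale, to one of the spaces
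\begin{equation}\label{limits}
M_0\setminus\{o\},\qquad V_0\setminus\{0\},\qquad V .
\end{equation}
The last case occurs exactly when $r(q_s)/s$ stays bounded.

Fix $\alpha\in(0,1)$. Let $\|u\|_{k,\beta}$ be the supremum over $q\in M_{s^3}$ of $r(q)^{-\beta}$ times the $C^{k,\alpha}$ norm of $u$ on a ball of fixed small radius about $q$, for the metric $r(q)^{-2}\widetilde\omega_s$. By \eqref{error},
\begin{equation}\label{small}
\|f_s\|_{0,-5/2}\le \mathrm{const}\cdot(R^{5/2+\lambda}+s^3R^{-1/2})=o(s^{5/2}).
\end{equation}
Choose base points $b_s\in M_{s^3}$ converging to a smooth point of $M_0$, and write $\Delta_su=\operatorname{tr}_{\widetilde\omega_s}dd^cu$.

\begin{lemma}\label{linear}
There is a constant $N$, independent of small $s$, such that
$$
\|u\|_{2,-1/2}+|c|\le N\,\|\Delta_su+c\|_{0,-5/2}
$$
for all $c\in\R$ and all $u\in C^{2,\alpha}(M_{s^3})$ with $u(b_s)=0$.
\end{lemma}

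\begin{proof}
The integrals of $r^{-5/2}$ over $M_{s^3}$ are uniformly bounded, so integration gives the bound for $c$. We may thus assume $c=0$. Suppose that the estimate fails along a sequence $s\to0$. By the Schauder estimates there are then functions $u_s$ with $\sup r^{1/2}|u_s|=1$, $u_s(b_s)=0$ and $\|\Delta_su_s\|_{0,-5/2}\to0$. Rescale at points where the supremum is attained. In the limit we get a nonzero harmonic function $u=O(r^{-1/2})$ on one of the spaces \eqref{limits}.

On $M_0\setminus\{o\}$, integration by parts shows that $u$ is constant, and $u$ vanishes at $\lim b_s$. On the cone $u=0$, since no homogeneous harmonic function has degree in $(-4,0)$. On $V$ we get $u=0$ from the maximum principle. Each case is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{metric}]
We solve
$$
\log\frac{(\widetilde\omega_s+dd^cu)^3}{\widetilde\omega_s^3}+c+f_s=0,\qquad u(b_s)=0 .
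$$
The linear part $(u,c)\mapsto\Delta_su+c$ is bijective, and Lemma \ref{linear} bounds its inverse. Consider the ball $\|u\|_{2,-1/2}+|c|\le\varepsilon s^{5/2}$ for a small $\varepsilon>0$. Since $r\ge c_0s$, the scale invariant $C^{0,\alpha}$ norm of $dd^cu$ is at most a constant times $\varepsilon$ there. So the nonlinear remainder, measured in $\|\cdot\|_{0,-5/2}$, has Lipschitz constant at most a constant times $\varepsilon$ on this ball. By \eqref{small} and the contraction principle there is a solution with $\|u\|_{2,-1/2}+|c|=o(s^{5/2})$.

Put $\omega_s=\widetilde\omega_s+dd^cu$ and $\Omega_s=e^{-c/2}\Omega_\cM$. The difference $\omega_s-\widetilde\omega_s$ tends to zero in the scale invariant $C^{0,\alpha}$ norm. By elliptic regularity it does so in all higher norms too. Now (a) and (b) follow from the description of $\widetilde\omega_s$ and from \eqref{limits}.
\end{proof}

\section{Deformations of the singular cycle}

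We first recall the stability of $C$ (see \cite{J2,Ha}). The link of $C$ is a flat torus, which we identify with $T$. The character given by $k\in\Z^3/\Z(1,1,1)$ is an eigenfunction of its Laplacian with eigenvalue $3|k|^2-(k_1+k_2+k_3)^2$. The eigenvalues less than $8$ are $0$, $2$ and $6$, with multiplicities $1$, $6$ and $6$. A homogeneous harmonic function of degree $\beta$ on $C$ corresponds to the eigenvalue $\beta(\beta+1)$. Those with $0\le\beta\le9/4$ are therefore the constants, the real linear functions, and the Hamiltonians of the space $\mathfrak m\subset\mathfrak{su}(3)$ of matrices with zero diagonal.

\begin{lemma}\label{rigid}
If a cone in $\C^3$ is calibrated by $\re(dz_1\wedge dz_2\wedge dz_3)$ and its link is sufficiently $C^1$-close to that of $C$, then it lies in the $SU(3)$-orbit of $C$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of such cones outside the orbit whose links converge to that of $C$. The convergence is smooth by elliptic regularity. The links are Legendrian, so they are graphs of the $1$-jets of functions $u_i\neq0$ on $T$. Moving the cones by $SU(3)$, we may assume that $u_i$ is orthogonal to the eigenspace with eigenvalue $6$. By \cite[Theorem 8.6]{FHY} or \cite{Oh}, this eigenspace is the kernel of the linearized equation. By elliptic estimates a subsequence of $u_i/\|u_i\|_{L^2}$ converges to a nonzero element of the kernel, which is a contradiction.
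\end{proof}

The next proposition is a case of Joyce's deformation theory \cite{J2}. We give a proof because we need it for structures which are defined only near $L$.

\begin{proposition}\label{exist}
Let $U\subset V$ be a smoothly bounded, relatively compact neighborhood of $L$. Let $(J_i,\omega_i,\Omega_i)$ be almost Calabi-Yau structures on $\overline U$ converging smoothly to that of $V$, with $\omega_i$ exact. Then for large $i$ there is a special Lagrangian cycle for $(J_i,\omega_i,\Omega_i)$ which is homologous to $L$ in $U$.
\end{proposition}

\begin{proof}
The forms $\omega_i-\omega_V$ have primitives tending to zero. By Moser's method we may shrink $U$ and assume $\omega_i=\omega_V$. Multiplying $\Omega_i$ by constants tending to $1$, we may assume $\int_L\im\Omega_i=0$. Put $\Omega_\infty=\Omega_V$. Near $p_0$ and $p_1$ we work in the Darboux charts of Lemma \ref{L}, and we write $d\zeta=d\zeta_1\wedge d\zeta_2\wedge d\zeta_3$.

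We first introduce parameters which move the two cones. For $b$ near $p_j$ choose $G_i(b)\in Sp(6,\R)$ such that $G_i(b)^*(\Omega_i|_b)$ is a real multiple of $d\zeta$. We can take it to be a smooth function of $\Omega_i|_b$ which is the identity at $\Omega_V|_{p_j}=\pm d\zeta$. For small $e=(b_j,B_j)_{j=0,1}\in(\C^3\oplus\mathfrak m)^2$, the affine map
$$
\zeta\mapsto b_j+G_i(b_j)\exp(B_j)\,\zeta
$$
is the time one flow of a small polynomial of degree at most two without constant term. Cutting off these two polynomials, we obtain a Hamiltonian diffeomorphism $H_{i,e}$ of $U$ which equals the affine maps near $p_0$ and $p_1$. At these two points $H_{i,e}^*\Omega_i$ is a real multiple of $d\zeta$.

Let $C^{k,\alpha}_\beta$ be the weighted H\"older space of functions on $L'$ which are of order $|\zeta|^\beta$ at both ends. Let $\chi$ be a smooth function equal to $1$ near $p_0$ and to $0$ near $p_1$. Take a Lagrangian neighborhood of $L'$ which is equivariant under dilations near the ends \cite[\S4]{J1}. For small $u\in C^{2,\alpha}_{9/4}\oplus\R\chi$ let $\sigma_u:L'\to U$ be the graph of $du$, and define
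$$
\mathcal F_i(e,u)=\frac{\sigma_u^*H_{i,e}^*\im\Omega_i}{d\mathrm{vol}_{L'}} .
$$
Near the ends $H_{i,e}^*\im\Omega_i$ is a constant multiple of $\im d\zeta$, which vanishes on $C$, plus a term $O(|\zeta|)$. Hence $\mathcal F_i$ is a $C^1$ map into $C^{0,\alpha}_{1/4}$, and $\mathcal F_i\to\mathcal F_\infty$ in $C^1$ near the origin. By Stokes' theorem its values lie in the hyperplane $\mathcal H$ of functions with integral zero. Also $\mathcal F_\infty(0,0)=0$.

By McLean's formula \cite{Mc}, the derivative of $\mathcal F_\infty$ at the origin is, up to signs,
\begin{equation}\label{derivative}
(e,u)\mapsto\Delta_{L'}(h_e+u).
\end{equation}
Here $h_e$ is the Hamiltonian of $\frac{d}{d\varepsilon}H_{\infty,\varepsilon e}|_{\varepsilon=0}$. Near $p_j$ it is the sum of the linear Hamiltonian of $b_j$, the quadratic Hamiltonian of $B_j$, and a quadratic form depending linearly on $b_j$.

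Suppose that $h_e+u$ is harmonic. Integration by parts shows that it is constant, and it vanishes at $p_1$. Comparing the terms of degree $0$, $1$ and $2$ at the two ends, we see in turn that the coefficient of $\chi$, the $b_j$ and the $B_j$ vanish. Then $u=0$, so \eqref{derivative} is injective.

By \cite{LM} (see \cite[\S2]{J1}), the operator $\Delta_{L'}:C^{2,\alpha}_{9/4}\to C^{0,\alpha}_{1/4}$ is Fredholm. Its index is minus the number of homogeneous harmonic functions of degree in $[0,9/4]$ on the two cones, namely $-2(1+6+6)=-26$. We have added $24+1$ dimensions to the domain and removed one from the target. So \eqref{derivative} has index zero as a map to $\mathcal H$, and it is an isomorphism.

The inverse function theorem gives a small zero $(e_i,u_i)$ of $\mathcal F_i$ for large $i$. The closure of $H_{i,e_i}\sigma_{u_i}(L')$ is the required cycle.
\end{proof}

\section{Singularities and the Liouville class}

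In this section we study arbitrary special Lagrangians close to $C$. Let $\eta=d^c|\zeta|^2$ be the Liouville form of $\C^3$. It is closed on Lagrangian submanifolds and invariant under $SU(3)$, and translations change it by exact forms. We identify $H^1(T,\R)$ with $\ft^*$. Since $\eta(\xi)=\frac12\sum_j\xi^j|\zeta_j|^2$ for $\xi\in\ft$, the class of $\eta$ on a free $T$-orbit in $A_j^a$ is
\begin{equation}\label{flux}
\tfrac a2\,\epsilon_j\in Y\setminus\{0\}.
\end{equation}

We shall use the following classification. Recall that a tangent cone of multiplicity one with smooth link is unique, both at a point and at infinity \cite{Si}.

\begin{theorem}[Imagi {\cite[Theorem 1.1]{Im1}}]\label{Imagi}
A special Lagrangian integral current without boundary in $\C^3$ which is asymptotic at infinity to $C$ with multiplicity one is a translate of $C$ or of some $A_j^a$, with multiplicity one.
\end{theorem}

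Let $B\subset\C^3$ be the ball of radius $4\rho_0$ about the origin. Let $(J_i,d\eta,\Omega_i)$ be almost Calabi-Yau structures on $B$ which converge smoothly to a structure that is standard at the origin. Let $S_i$ be integral currents without boundary in $B$, calibrated by $\re\Omega_i$, which converge to $C\cap B$ with multiplicity one. By Allard's theorem \cite{Al} the convergence is smooth away from the origin. For large $i$ the torus $S_i\cap\{|\zeta|=\rho_0\}$ is thus identified with $T$, and $\eta$ defines a class $c_i\in\ft^*$.

\begin{proposition}\label{neck}
After passing to a subsequence, one of the following holds.
\begin{enumerate}
\item[(i)] We have $c_i=0$. There are points $x_i\to0$ such that $\spt S_i\cap\{|\zeta-x_i|\le\rho_0\}$ is homeomorphic to a cone over $T^2$ with vertex $x_i$. Away from $x_i$ the current is smooth of multiplicity one there, and its tangent cone at $x_i$ is isomorphic to $C$.
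\item[(ii)] We have $c_i\neq0$, and $c_i/|c_i|$ converges to a point of $Y$.
\end{enumerate}
\end{proposition}

\begin{proof}
The argument is a version of the bubbling analysis in \cite{Im1}. Fix a small $\varepsilon>0$. We call $(x,\rho)$ \emph{good} for a current $S$ if, on $\{1/2<|\zeta|<2\}$ with the cylindrical metric, $\rho^{-1}(S-x)$ is a multiplicity one normal graph of $C^1$ norm at most $\varepsilon$ over $gC$ for some $g\in SU(3)$. This condition passes to limits. By Lemma \ref{rigid} we can choose $\varepsilon$ so that any calibrated cone which satisfies it with $2\varepsilon$ in place of $\varepsilon$ is an $SU(3)$-image of $C$.

Let $\rho_i\ge0$ be the least number for which there is a point $x_i$, with $|x_i|\le\rho_0$, such that $(x_i,\rho)$ is good for $S_i$ for all $\rho\in(\rho_i,\rho_0]$. The smooth convergence away from the origin gives $\rho_i\to0$. A limit point of $x_i$ is good for $C$ at all small scales, so $x_i\to0$.

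Let $\Theta$ be the density of $C$ at its vertex. Rescale $S_i$ about any points tending to the origin, at any scales tending to zero. By the monotonicity formula a subsequence converges to a special Lagrangian current in flat $\C^3$ whose mass ratios are at most $\Theta$.

\emph{Case 1: $\rho_i=0$ along a subsequence.} Then $S_i$ is smooth in the punctured ball about $x_i$, and it meets every sphere about $x_i$ in that ball transversally in a torus. The periods of $\eta$ on the torus of radius $\rho$ are independent of $\rho$ and are $O(\rho^2)$. Hence $c_i=0$. A linear map close to the identity makes the structure at $x_i$ standard, up to a positive factor in $\Omega_i$. By the choice of $\varepsilon$ it takes the tangent cone at $x_i$ to an $SU(3)$-image of $C$. So (i) holds.

\emph{Case 2: $\rho_i>0$ for all large $i$.} Let $S$ be a subsequential limit of $\rho_i^{-1}(S_i-x_i)$. The pair $(0,\rho)$ is good for $S$ for every $\rho>1$, so the tangent cone of $S$ at infinity is $gC$ for some $g\in SU(3)$. By Theorem \ref{Imagi}, either $S=gC+b$ or $S=gA_j^a+b$.

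Suppose that $S=gC+b$, and put $x_i'=x_i+\rho_ib$. By the minimality of $\rho_i$ there is $\rho_i'\in(\rho_i/2,\rho_0]$ such that $(x_i',\rho_i')$ is not good. The smooth convergence to $C$ and to $S$ away from their vertices shows that $\rho_i'\to0$ and $\rho_i'/\rho_i\to\infty$. Let $S'$ be a subsequential limit of $(\rho_i')^{-1}(S_i-x_i')$. The mass ratio of $S_i$ at $(x_i',\rho_i)$ tends to $\Theta$. By monotonicity all mass ratios of $S'$ about the origin are at least $\Theta$, hence equal to $\Theta$. So $S'$ is a cone. Since $|x_i'-x_i|/\rho_i'\to0$, the pair $(0,1)$ is good for $S'$. Thus $S'$ is an $SU(3)$-image of $C$. By Allard's theorem $(x_i',\rho_i')$ is then good for large $i$, which is a contradiction.

Therefore $S=gA_j^a+b$. For $\rho_i<\rho\le\rho_0$ the tori $\Sigma_{i,\rho}=S_i\cap\{|\zeta-x_i|=\rho\}$ form an isotopy in $S_i$, along which the class of $\eta$ is constant. Each of them is a small graph over the link of some $g'C$, and this identifies $H^1(\Sigma_{i,\rho},\R)$ with $\ft^*$. The stabilizer of $C$ in $SU(3)$ has identity component $T$, so it normalizes $T$ and permutes $\epsilon_1,\epsilon_2,\epsilon_3$. For small $\varepsilon$ the identification is therefore independent of $g'$, and constant along the isotopy, up to such a permutation. We evaluate the class at $\rho=N\rho_i$ for a large fixed $N$. By \eqref{flux},
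$$
c_i=\rho_i^2\bigl(\tfrac a2\,\epsilon_{j(i)}+o(1)\bigr)
$$
for some indices $j(i)$. So (ii) holds along a subsequence.
\end{proof}

\section{Special Lagrangian cycles in the vanishing class}

\begin{proof}[Proof of Theorem \ref{main}]
We claim that the theorem holds, for every sufficiently small $s$, with $M=M_{s^3}$, the structure $(\omega_s,\Omega_s)$ and the class $\delta=[m_sL]$. The holonomy is $SU(3)$ because $M$ is a simply connected compact Calabi-Yau threefold.

Suppose that the claim is false. Then there is a sequence $s_i\to0$ such that (1) or (2) fails for almost Calabi-Yau structures on $M_{s_i^3}$ arbitrarily close to $(\omega_{s_i},\Omega_{s_i})$. For each $i$ choose such a structure, so close that (a) and (b) of Theorem \ref{metric} still hold for the chosen sequence. Let $(J_i,\omega_i,\Omega_i)$ be this structure with the K\"ahler form multiplied by $s_i^{-2}$ and the holomorphic form by $s_i^{-3}$. Through $m_{s_i}$ we regard compact subsets of $V$ as subsets of $M_{s_i^3}$. Multiplying $\Omega_i$ by constants tending to $1$, we may assume $\int_L\Omega_i>0$.

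By Proposition \ref{family} (3), the form $\omega_i$ is exact on $M_{s_i^3}\cap\cN$, whatever its cohomology class is. Proposition \ref{exist} shows that (1) holds for large $i$. So there are special Lagrangian cycles $S_i$ in the class of $L$ for which (2) fails. They are calibrated by $\re\Omega_i$, and their masses $\int_L\Omega_i$ tend to the mass of $L$.

We first show that $S_i\to L$. Suppose that, along a subsequence, there are points $q_i\in\spt S_i$ with $r(q_i)/s_i\to\infty$. By (b) and the monotonicity formula, for each fixed $N$ the mass of $S_i$ in the ball of radius $N$ about $q_i$ is eventually at least $N^3$. This contradicts the bound on the masses. Hence the supports of the $S_i$ lie in a fixed compact subset of $V$. A subsequence converges to a compactly supported integral cycle which is calibrated by $\re\Omega_V$ and has the same mass as $L$. By Theorem \ref{unique} this cycle is $L$. The supports converge in the Hausdorff sense, and by Allard's theorem the convergence is smooth, with multiplicity one, away from $p_0$ and $p_1$.

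As in Proposition \ref{exist}, we may assume that $\omega_i=\omega_V$ near $L$. Outside small balls about $p_0$ and $p_1$, the cycle $S_i$ is a Lagrangian graph over a part of $L'\cong T\times(0,1)$. The restriction of $d^c\varphi$ to this graph defines a class $c_i\in H^1(T,\R)=\ft^*$. On each of the two Darboux balls $d^c\varphi$ differs from $\eta$ by an exact form. So the class attached to $S_i$ in section 7 is $c_i$ at $p_0$. At $p_1$ it is $-c_i$, because the chart there is $\zeta\circ\iota$ and $\iota$ inverts $T$ by \eqref{iota}.

Apply Proposition \ref{neck} at both points, at $p_1$ after reversing the signs of $\Omega_i$ and $S_i$. If $c_i\ne0$ along the resulting subsequence, then (ii) holds at both points. The limit of $c_i/|c_i|$ is then a unit vector in $Y\cap(-Y)$, contrary to \eqref{YY}. So (i) holds at both points. Thus $S_i$ has multiplicity one and consists of a smooth cylinder over $T^2$ closed up by two cone points, with tangent cones isomorphic to $C$. This is (2), contrary to the choice of $S_i$, and the claim follows.

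Finally, a closed immersed special Lagrangian submanifold defines a special Lagrangian cycle whose tangent cones are all unions of planes. By (2) it cannot lie in $\delta$.
\end{proof}

\end{document}
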